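# Planar long-range diffusion-limited aggregation beyond Kesten's exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study diffusion-limited aggregation on $\mathbb Z^2$ driven by a symmetric random walk whose steps have a power-law tail of index $\alpha>2$. We prove that, for some $\varepsilon_0>0$ and all $2<\alpha\le3+\varepsilon_0$, the $n$-particle aggregate has diameter $n^{2/\alpha}$ up to logarithmic factors. For $\alpha>3$ the walk has a finite third moment, and the growth exponent lies strictly between the trivial value $1/2$ and Kesten's value $2/3$. The main step shows that growth on the sides of a fast arm would produce more capacity than is available.

## 1 Introduction

Release random walkers one at a time from far away, and let each stick to the cluster of its predecessors when it first runs into it. The result is diffusion-limited aggregation (DLA), introduced by Witten and Sander [WS]. The basic question is the value of the exponent $\beta$ for which $n$ particles span a distance $n^\beta$. In the plane one expects a fractal, of dimension $1/\beta$ close to $1.7$.

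For simple random walk on $\mathbb Z^2$, volume gives $\beta\ge1/2$, and Kesten [K] proved $\beta\le2/3$ in 1987. Neither exponent has been improved; see [DJ] for a recent account. Kesten's bound rests on Beurling's estimate, which is attained by a straight needle. Going below $2/3$ therefore requires showing that needles cannot persist. This is not evident even numerically, since in large lattice simulations the effective dimension drifts towards $3/2$ [GB].

Amir, Angel, Benjamini and Kozma [AABK] proposed long jumps as a route to exact exponents. Their walker is frozen at the site from which it tries to jump onto the aggregate. They determined $\beta$ for a wide range of walks on $\mathbb Z$; see also [AAK, A]. Planar models with heavy tails were simulated in [Me, OLS]. Here we take the model of [AABK] to the plane, for walks that converge to Brownian motion.

Let $p$ be a symmetric probability distribution on $\mathbb Z^2$ satisfying
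$$\Lambda^{-1}|x|^{-2-\alpha}\le p(x)\le\Lambda|x|^{-2-\alpha}\qquad(x\ne0).\tag{1}$$
Let $D_n$ be the diameter of the $n$-particle aggregate grown from the origin.

**Theorem 1.** *For every $\Lambda$ there is $\varepsilon_0>0$ such that, if (1) holds with $2<\alpha\le3+\varepsilon_0$, then almost surely, for all large $n$,*
$$\frac{n^{2/\alpha}}{\log\log n}\le D_n\le n^{2/\alpha}\log^2n .$$

For example, take $p(x)$ proportional to $|x|^{-2-\alpha}$ with $\alpha$ slightly above $3$. Then the growth exponent exists, and the dimension $1/\beta=\alpha/2$ lies strictly between $3/2$ and $2$. We know of no random walk on $\mathbb Z^2$ for which a bound with exponent below $2/3$ had been proved. The theorem does not cover simple random walk, and our $\varepsilon_0$ is very small.

The lower bound is the single-jump argument of [AABK]. For the upper bound we treat logarithmic capacity as a budget. Call the increase in capacity caused by a particle its *energy*. The first $n$ particles have total energy $O(\log n)$. We show that to advance a distance $r$ into empty space in time $\theta$, the aggregate must, with high probability, spend energy $E$ nearby with
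$$E\theta^2\ge q\,r^\alpha ,\tag{2}$$
where $q$ is a small constant. Capacity increments were related to growth by Halsey [H], and Losev and Smirnov [LS] used them to reprove Kesten's bound. We borrow this idea from them.

Concatenating $L$ advances multiplies each of $r$, $E$ and $\theta$ by $L$. So (2) passes to larger scales when $\alpha<3$, provided shortcuts through long jumps are controlled. They save a fraction $O(q)$ of the distance per dyadic scale. For $\alpha>3$ concatenation gives only $E\theta^2\gtrsim r^3$, which is Kesten's exponent again.

The missing energy is on the sides of the arm. Take $\alpha=3$, and look a distance $s$ behind a tip for which (2) is sharp. Jumps of length $h=qs$ have coated the arm there. Jumps of length $2^jh$ have occurred along a fraction $2^{-j}$ of it. Each has founded a colony of radius at least $h$, which stops a nearby walker with probability about $1/j$. The jumps of length $2^jh$ thus push the effective boundary outwards by about $h/j$. Since $\sum1/j$ diverges, the sides consume a fraction of the budget per scale that is much larger than $q$. This outweighs the shortcuts, and the surplus lets us pass $\alpha=3$.

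It is natural to guess that $\beta=2/\alpha$ continues to hold until it meets the exponent of ordinary DLA. Our method does not locate that transition.

**Roadmap.** Section 2 collects the potential theory, and Section 3 proves the lower bound. Section 4 makes (2) precise, deduces Theorem 1 from it, and proves it for $\alpha<3$. Sections 5 and 6 estimate the growth on the sides of an arm. Section 7 treats $\alpha\ge3$.

## 2 Preliminaries

### 2.1 Notations

We assume $2<\alpha\le4$. Constants $c,C$, and those implicit in $\approx$, depend only on $\Lambda$ when $3\le\alpha\le4$. When $\alpha<3$ they may also depend on $\alpha$.

$B(z,\rho)$ is the set of lattice points within distance $\rho\ge1$ of $z$. A *dyadic* number is one of $1,2,4,\dots$. For dyadic $\ell$, the *$\ell$-squares* are the tiles of side $\ell$ in the usual nested tilings of $\mathbb Z^2$. For a square $Q$, the concentric enlargements are $3Q$ and $5Q$. We write $\operatorname{av}_Df$ for the average of $f$ over $D$, $\langle f,f'\rangle=\sum ff'$, and $|m|$ for the total mass of a measure $m$. Put
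$$\Delta f=p*f-f,\qquad\mathcal D(f)=\tfrac12\sum_{x,y}p(x-y)(f(x)-f(y))^2 .$$
Let $\mathcal D_Q(f)$ be the same sum restricted to nearest neighbours in $Q$. Finally, $g_D$ is the Green function of the walk killed on leaving $D$. We also use it as an operator.

### 2.2 Gluing measure and energy

On $[-\pi,\pi]^2$ we have $1-\hat p(\xi)\approx|\xi|^2$, and $1-\hat p$ differs from its quadratic Taylor term by $O(|\xi|^{2+c})$. The Fourier integral for the potential kernel $a$ therefore gives
$$a(x)=\gamma\log(1+|x|)+O(1),\qquad\gamma\approx1.\tag{3}$$

Let $A$ be finite and nonempty, and let $H_A$ be its harmonic measure from infinity. Let $u_A(x)$ be the expected number of visits to $x$ made by a walk from infinity before it hits $A$. This function vanishes on $A$ and decreases as $A$ grows. By [S, §14],
$$u_A=a*H_A-\operatorname{Cap}(A),\qquad\Delta u_A=H_A,\tag{4}$$
where the constant $\operatorname{Cap}(A)$ is the logarithmic capacity. In particular $u_{\{0\}}=a$, and
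$$0\le\operatorname{Cap}(A)\le\gamma\log(1+\operatorname{diam}A)+C.\tag{5}$$

As in [AABK, §2], the next particle is glued at $x$, by an attempted jump to $y\in A$, with probability $p(x-y)u_A(x)$. We call $y$ the *parent* of $x$, and $|x-y|$ the length of its *link*.

We let particles arrive at rate one. Write $A(t)$ for the aggregate at time $t$, and $u_t=u_{A(t)}$. Unless stated otherwise, $A(0)$ is an arbitrary finite nonempty set. The *energy* of a particle is the increase of $\operatorname{Cap}$ at its birth. We write $\mathcal E(D\times J)$ for the total energy of the particles born in $D$ during the time interval $J$.

**Lemma 2.1.** *Let $D$ be finite, $t_0\le t$, and $S=A(t_0)\cup(A(t)\setminus D)$. Then*
$$\mathcal D(u_S-u_t)=\langle H_{A(t)},u_S\rangle\le\mathcal E(D\times(t_0,t])\le\langle H_{A(t_0)\cup D},u_{t_0}\rangle .$$

*Proof.* For $A\subset A'$, (4) and the symmetry of $a$ give
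$$\operatorname{Cap}(A')-\operatorname{Cap}(A)=\langle H_{A'},u_A\rangle .$$
Put $v=u_A-u_{A'}$. The right side equals $-\langle v,\Delta v\rangle$, which is $\mathcal D(v)$ by (4) and Plancherel's formula.

In particular, adding $x$ to $A$ increases the capacity by $H_{A\cup\{x\}}(x)u_A(x)$. Both factors decrease in $A$. Now take the particles born in $D$ during $(t_0,t]$, in order of birth. Adding them to $S$ gives increments no larger than their energies. Adding them to $A(t_0)$ gives increments no smaller. ∎

### 2.3 Harmonic functions

Let $B=B(z,\rho)$, and let $X$ be the position at which the walk from $x\in B$ leaves $B$. For $y\in B$ we have $g_B(x,y)=\mathbb E\,a(X-y)-a(x-y)$. The mean exit time is $O(\rho^2)$, so $\mathbb E|X-z|\le C\rho$. By (3),
$$\gamma\log\frac{c\rho}{1+|x-y|}\le g_B(x,y)\le\gamma\log\frac{C\rho}{1+|x-y|}.\tag{6}$$
The upper bound holds for all $x,y\in B$, and the lower bound when also $y\in B(z,\rho/2)$.

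Write $B^*=B(z,b\rho)$, where the constant $b\ge4$ is so large that $g_{B^*}\ge1$ on $B(z,2\rho)\times B(z,2\rho)$.

**Lemma 2.2.** *Let $f\ge0$ on $\mathbb Z^2$, and write $g=g_{B^*}$.*

1. *If $\Delta f\le\omega$ on $B^*$, where $\omega\ge0$, then $(\operatorname{av}_Bf^2)^{1/2}\le C\min_B(f+g\omega)$.*
2. *If $\Delta f=0$ on $B^*$, then $\max_Bf\le C\min_Bf$.*

*Proof.* Replacing $f$ by $f+g\omega$, we may assume $\Delta f\le0$ on $B^*$. Let $B'=B(z,2\rho)$. Let $\tilde f(x)$ be the expected value of $f$ at the first visit to $B'$ of the walk from $x$, killed on leaving $B^*$. Then $\tilde f\le f$, with equality on $B'$. Moreover $\tilde f=gm$ for the measure $m=-\Delta\tilde f$ on $B'$. Hence $\min_Bf\ge|m|$, while (6) gives $(\operatorname{av}_Bf^2)^{1/2}\le C|m|$.

If $f$ is harmonic, then $m=p*(f-\tilde f)$ on $B'$. Since $f-\tilde f\ge0$ vanishes on $B'$, (1) shows that the values of $m$ on $B(z,3\rho/2)$ are comparable. They are therefore at most $C|m|\rho^{-2}$, and (6) gives $\max_Bf\le C|m|$. ∎

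**Lemma 2.3.**

1. *If $A(t_0)\cap B^*=\emptyset$, then $\mathcal E(B\times(t_0,\infty))\le C\min_Bu_{t_0}^2$.*
2. *There is $c_*>0$ with the following property. Suppose $\operatorname{av}_Bu_A\ge\nu$. Suppose also that $\{x\in B:u_A(x)\le c_*\nu\}$ carries a probability measure $m$ with $\langle m,g_{B^*}m\rangle\le K$. Then, in state $A$, particles are born in $B^*$ at rate at least $c\nu/K$.*

*Proof.* Write $g=g_{B^*}$.

(1) Let $A'=A(t_0)\cup B$. The nonnegative function $u_{t_0}-u_{A'}$ has Laplacian $-H_{A'}$ on $B^*$. Thus $u_{t_0}\ge gH_{A'}\ge H_{A'}(B)$ on $B$. Now apply Lemmas 2.1 and 2.2(2).

(2) Put $f=u_A1_{B^*}$ and $\omega=1_{A\cap B^*}\,(p*f)$. Then $\Delta f\le\omega$ on $B^*$, and the birth rate is at least $|\omega|$. If $c_*$ is small, Lemma 2.2(1) gives $g\omega\ge c\nu$ on the support of $m$. Let $m'$ be the restriction of $m$ to $\{gm\le2K\}$. Then $|m'|\ge1/2$, and $gm'\le2K$ everywhere by the maximum principle. Hence $c\nu\le\langle m',g\omega\rangle\le2K|\omega|$. ∎

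For a finitely supported measure $m$ and dyadic $\ell$, let
$$\psi_\ell(m)=\sum_{\ell\text{-squares }Q}m(Q)^2,\qquad I_\ell(m)=\sum_{\text{dyadic }k\le\ell}\psi_k(m).$$
Clearly $\psi_{2k}\le4\psi_k$. Also $\psi_k(m)$ is comparable to the $m\otimes m$ measure of $\{|x-y|\le k\}$. Using the Fejér kernel, it is comparable to $k^2\int_{|\xi|_\infty\le\pi/k}|\hat m|^2$ as well. Summing over $k$ gives, for each fixed $K\ge2$,
$$I_\ell(m)\approx\sum_{x,y}m(x)m(y)\log_+\frac{K\ell}{1+|x-y|}\approx\int\min(\ell^2,|\xi|^{-2})\,|\hat m(\xi)|^2d\xi.\tag{7}$$

If $m$ is supported on a square $Q$ of side at most $8\ell$, then for every function $v$,
$$\big|\langle m,v\rangle-|m|\operatorname{av}_Qv\big|^2\le C\,I_\ell(m)\,\mathcal D_Q(v).\tag{8}$$
To see this, integrate the standard bound $|v(x)-\operatorname{av}_Qv|\le C\sum_{y\in Q}|\nabla v(y)|/(1+|x-y|)$ against $m$, and use Cauchy–Schwarz and (7).

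Finally, let $Q$ have side $\ell$. Let $\chi_Q$ be a smooth cutoff that equals one on $Q$ and vanishes beyond distance $\ell/2$ from $Q$. Symmetry and finite variance give $|\Delta\chi_Q|\le C\ell^{-2}$. The sum of $\Delta\chi_Q$ outside $3Q$ is at most $C\ell^{2-\alpha}$. So for bounded $f\ge0$,
$$\langle\Delta f,\chi_Q\rangle\le C\operatorname{av}_{3Q}f+C\ell^{2-\alpha}\sup f.\tag{9}$$

## 3 The lower bound

Suppose $|A|\ge n$ and $\operatorname{diam}A\le r$. By (3)–(5), $u_A\ge1$ at all sites at distance at least $Cr$ from $A$. The next particle is therefore glued farther than $r$ from $A$ with probability at least $cnr^{-\alpha}$. It follows that
$$\mathbb P(D_{2n}\le r)\le\exp(-cn^2r^{-\alpha}).$$
Take $r=(4n)^{2/\alpha}/\log\log n$. The probabilities are summable over dyadic $n$, so Borel–Cantelli and monotonicity give the lower bound in Theorem 1. ∎

## 4 The cost of an advance

### 4.1 Reduction of the upper bound

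Put $M=4b+20$. Suppose $A(0)\cap B(z,Mr)=\emptyset$, and let $\tau$ be the time of the first birth in $B(z,r)$. Let $\operatorname{Adv}(z,r;E,\theta)$ be the event that

- $\tau\le\theta$;
- all particles born in $B(z,Mr)$ up to time $\tau$ have links of length at most $r$;
- $\mathcal E(B(z,Mr)\times(0,\tau))\le E$.

Fix a constant $\delta_0>0$, small enough in terms of $M$ for the two path counts below. Given $q>0$, the precise form of (2) is the following statement.

> $\mathsf H(r)$: for every $z$, every initial set avoiding $B(z,Mr)$, and all $E,\theta>0$ with $E\theta^2\le qr^\alpha$, we have $\mathbb P(\operatorname{Adv}(z,r;E,\theta))\le\delta_0$.

**Proposition 4.1.** *There is $\varepsilon_0=\varepsilon_0(\Lambda)>0$ such that, if $2<\alpha\le3+\varepsilon_0$, then for some $q>0$ and some dyadic $L\ge2$, $\mathsf H(L^i)$ holds for all $i\ge0$.*

We apply $\mathsf H(r)$ along paths that run backwards in time. For $z\in r\mathbb Z^2$, let $\sigma_z$ and $\tau_z$ be the first times at which the aggregate meets $B(z,(M+1)r)$ and $B(z,r)$ respectively. Call $z$ *$(E,\theta)$-cheap* if $\sigma_z<\infty$, the set $A(\sigma_z)$ avoids $B(z,Mr)$, and $\operatorname{Adv}(z,r;E,\theta)$ occurs for the process restarted at $\sigma_z$.

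If $\mathsf H(r)$ holds and $E_i\theta_i^2\le qr^\alpha$, the strong Markov property gives
$$\mathbb P\big(z_i\text{ is }(E_i,\theta_i)\text{-cheap for }i\le k,\text{ and }\tau_{z_i}\le\sigma_{z_{i+1}}\text{ for }i<k\big)\le\delta_0^k.\tag{10}$$

Let $y$ be a particle such that $B(y,2Mr)$ avoids $A(0)$. Suppose every particle born in this ball no later than $y$ has a link of length at most $r$. Let $z\in r\mathbb Z^2$ be a nearest point to $y$, and let $y^-$ be the particle born at time $\sigma_z$. The parent of $y^-$ lies outside $B(z,(M+1)r)$, so $y^-\notin B(z,Mr)$.

We call the move from $y$ to $y^-$ a *short step* at $z$. Its length is at most $2Mr$. Its *duration* is $\tau_z-\sigma_z$, and its *cost* is $\mathcal E(B(z,Mr)\times(\sigma_z,\tau_z))$. If the duration is at most $\theta$ and the cost at most $E$, then $z$ is $(E,\theta)$-cheap.

*Proof of the upper bound in Theorem 1, assuming Proposition 4.1.* Let $A(0)=\{0\}$ and let $t$ be large. Let $r$ be the least power of $L$ with $r^\alpha\ge t^2\log^3t$. Since $u_A(y+x)\le a(x)$ for $y\in A$, links longer than $r$ appear at rate at most $C|A|r^{-\alpha}\log r$. So one appears by time $t$ with probability at most $C/\log^2t$.

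Suppose that none appears, but that the aggregate leaves $B(0,2Mr(k+2))$ by time $t$, where $k=\lceil2\log\log t\rceil$. Make $k$ successive short steps from the first particle outside this ball. By (5) each costs at most $E=C\log t$, so each is made at an $(E,t)$-cheap site. Also $Et^2\le qr^\alpha$.

There are at most $Ck^2C_M^k$ possible sequences of sites, where $C_M$ depends only on $M$. We take $\delta_0\le e^{-2}/C_M$. By (10), the event in question then has probability at most $C/\log^2t$.

Borel–Cantelli along dyadic $t$ now gives
$$\operatorname{diam}A(t)\le Ct^{2/\alpha}(\log t)^{3/\alpha}\log\log t$$
for all large $t$. Since $|A(t)|/t\to1$, the bound follows. ∎

### 4.2 Long links

Fix a finite set $\Omega$, a time window $(t_0,t_0+\theta]$, a stopping time $\sigma$, and $k\ge1$. Let $x$ be a particle with parent $x'$ and grandparent $x''$. Call $x$ a *fresh $k$-jump* if it is born in the window, no later than $\sigma$, and
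$$k\le|x-x'|\le2k,\qquad|x'-x''|\le2k,\qquad B(x'',4bk)\subset\Omega\setminus A(t_0).$$

**Lemma 4.2.** *The expected number of fresh $k$-jumps is at most*
$$C\theta^2k^{-\alpha}\,\mathbb E\,\mathcal E\big(\Omega\times(t_0,(t_0+\theta)\wedge\sigma)\big).$$

*Proof.* At a time $t<\sigma$ in the window, put $S=A(t_0)\cup(A(t)\setminus\Omega)$. Let $x''\in A(t)$ satisfy the last condition above. Then $u_S$ is harmonic on $B(x'',4bk)$. By Lemma 2.2(2), for all $t'\ge t$,
$$u_{t'}\le u_S\le Cu_S(x'')\quad\text{on }B(x'',4k).$$
The particle $x''$ acquires children at rate $H_{A(t)}(x'')$. Each child within distance $2k$ of it produces, in expectation, at most $C\theta k^{-\alpha}u_S(x'')$ fresh $k$-jumps. Sum over $x''$, use $\langle H_{A(t)},u_S\rangle\le\mathcal E(\Omega\times(t_0,t])$ from Lemma 2.1, and integrate over $t$. ∎

Take $\Omega=B(z,M)$, and let $\sigma$ be the first time the energy spent in $\Omega$ exceeds $E$. On $\operatorname{Adv}(z,1;E,\theta)$, the particle born at time $\tau$ is a fresh $1$-jump. This has probability at most $CE\theta^2$. Hence **$\mathsf H(1)$ holds for all small $q$.**

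### 4.3 The structure of a fast advance

Let $r$ and $L$ be dyadic, $R=Lr$ and $\Omega=B(0,MR)$. Suppose $A(0)\cap\Omega=\emptyset$. To prove $\mathsf H(R)$ it suffices to treat $z=0$ and $E\theta^2=qR^\alpha$.

Here and in Section 7 we label times by $T=Rt/\theta$, so that the available time is $R$. Let $T(y)$ be the birth time of $y$ in these units, with $T=0$ on $A(0)$. Call $y$ *leading* if $|y-x|\ge T(y)-T(x)$ for every earlier particle $x$.

**Lemma 4.3.** *There are constants $c_\#,c_1,L_0$ with the following property. Suppose $\mathsf H(r)$ holds, and*
$$L\ge L_0,\qquad q\log L\le c_\#,\qquad L^{\alpha-3}\le2 .$$
*Outside an event of probability $\delta_0/2$, $\operatorname{Adv}(0,R;E,\theta)$ implies that there are leading particles $y_1,\dots,y_N\in B(0,4R)$, born by time $\tau$, such that $N\ge cL$ and, with $T_i=T(y_i)$:*

1. *$T_{i+1}-T_i\ge c_1r$, and $\sum_i|y_{i+1}-y_i|\le3R$;*
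2. *there are disjoint intervals $J_i\subset(T_i-2Mr,T_i)$ with $\mathcal E(B(y_i,2Mr)\times J_i)\ge cL^{2-\alpha}E$.*

*Proof.* Let $\sigma$ be the first time the energy spent in $\Omega$ exceeds $E$. On the event of the advance, $\tau\le\sigma$. For dyadic $k\in[r,R/2]$, let $N_k$ be the total number of fresh $k$-jumps over the windows $(4Mki,4Mk(i+2)]$, $i\ge0$. By Lemma 4.2,
$$\mathbb E\sum_k3MkN_k\le C\sum_kk\Big(\frac{k\theta}R\Big)^2k^{-\alpha}E=CqR\sum_k(R/k)^{\alpha-3}\le CqR\log L .$$
If $c_\#$ is small, then $\sum_k3MkN_k\le R$ except with probability $\delta_0/4$. Assume this, and that the advance occurs.

Start from the particle born at time $\tau$. From the current particle $y\in B(0,4R)$, move to an earlier one by the first rule that applies.

(a) If $y$ is not leading, move to a particle $x$ with $|y-x|<T(y)-T(x)$.

(b) Suppose that for some dyadic $k\in[r,R/2]$ there is a particle $x$, born no later than $y$, with link length in $(k,2k]$ and $|x-y|\le10k+2Mr$. Take the largest such $k$, and move to the parent $x'$ of $x$.

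(c) Otherwise make a short step. This is possible because links in $\Omega$ have length at most $R$.

We claim that the particle $x$ in (b) is counted by $N_k$. By maximality of $k$, the link of $x'$ has length at most $2k$. Thus $B(x'',4bk)$ lies in $\Omega$, and all its points are at distance less than $4Mk$ from $y$. Since $y$ is leading, this ball was empty at time $\max(0,T(y)-4Mk)$. This proves the claim.

Moves of type (b) have length at most $3Mk$ and use distinct particles $x$, so their total length is at most $R$. Moves of type (a) also have total length at most $R$. Stop after $n_0=\lfloor L/(2M)\rfloor$ short steps, whose total length is again at most $R$. The path thus has length at most $3R$ and stays in $B(0,4R)$. It cannot reach $A(0)$, so all $n_0$ short steps are made.

In the original time units, define
$$\theta_1=\frac{2M\theta}L,\quad E_1=\frac{qr^\alpha}{\theta_1^2}=\frac{L^{2-\alpha}E}{4M^2},\qquad E_2=\frac{4E}{n_0},\quad\theta_2=\Big(\frac{qr^\alpha}{E_2}\Big)^{1/2}\ge\frac{c_1\theta}L.$$
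The sites of the short steps form a sequence in $r\mathbb Z^2\cap B(0,5R)$ of total length at most $4R$. There are at most $e^{CL}$ such sequences. By (10), the probability that half of the sites are $(E_1,\theta_1)$-cheap or $(E_2,\theta_2)$-cheap is at most
$$e^{CL}2^{n_0}(2\delta_0)^{n_0/2}\le e^{-L}\le\delta_0/4,$$
provided $\delta_0$ is small and $L_0$ is large.

Consider a short step that is cheap in neither sense. It starts from a leading particle, so its duration is at most $\theta_1$. Its cost therefore exceeds $E_1$. At most $n_0/4$ steps cost more than $E_2$, since their time intervals are disjoint. So at least $n_0/4$ steps have cost above $E_1$ and duration above $\theta_2$. Let the $y_i$ be their starting particles in order of birth, and let the $J_i$ be the corresponding intervals $(\sigma_z,\tau_z)$. ∎

*Proof of Proposition 4.1 for $\alpha<3$.* The particles in Lemma 4.3 account for energy at least $cL^{3-\alpha}E$ in $\Omega$ before time $\tau$. For large $L$ this exceeds $E$, which is impossible. Fix such an $L$, and then a small $q$. Then $\mathsf H(r)$ implies $\mathsf H(Lr)$. ∎

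## 5 Screening near a particle

The next lemma says that any particle soon screens its surroundings, whatever the rest of the aggregate does. The proof follows the colonies founded by long jumps, an idea used in one dimension in [AAK]. We need no independence between the colonies.

**Lemma 5.1.** *Let $Q$ be any square of dyadic side $\rho$ that meets $A(0)$. Let $\nu,\theta>0$ and $Y=\nu\theta\rho^{-\alpha/2}$. The expected proportion of sites of $Q$ at which $u_\theta>\nu$ is at most $CY^{-1/10}$.*

*Proof.* Put $\delta=Y^{-1/10}$. We prove the bound $4\delta$ for $Y\ge Y_0$ by induction on $\rho$, where $Y_0$ is a large constant. Choose a dyadic $k\in[Y^{1/5},2Y^{1/5})$. Let $F_t=\{x\in Q:u_t(x)>\nu\}$. This set decreases in $t$.

Suppose $\rho\le k$. A site of $F_t$ becomes occupied at rate at least $c\nu\rho^{-2-\alpha}$. Since $\nu\theta\rho^{-2-\alpha}\ge cY^{1/5}$, the bound follows.

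Suppose $\rho>k$. Divide $Q$ into $k^2$ equal subsquares, and the time interval into four equal parts.

In the first part, apply the induction hypothesis to a subsquare meeting $A(0)$, at level $c\delta\nu$ with $c$ small. The new parameter is at least $cY^{11/10}$. So, except with probability $o(\delta)$, we afterwards have $u_t\le c\delta\nu$ on half of that subsquare.

In the second part, apply Lemma 2.3(2) with the uniform measure on this half, for which $K\le C\log k$. As long as $|F_t|\ge\delta|Q|$, particles are born within distance $C\rho$ of $Q$ at rate at least $c\delta\nu/\log k$. Put $N=c\delta\nu\theta/\log k\ge Y^{1/2}$. Except with probability $e^{-cN}$, either $|F_t|$ falls below $\delta|Q|$, or $N$ such particles are born.

In the latter case, during the third part, a subsquare in which $F_t$ has density at least $\delta$ receives particles at rate at least
$$cN\rho^{-2-\alpha}\,\nu\,\delta(\rho/k)^2\ge4Y/\theta .$$
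So for each subsquare, except with probability $e^{-Y}$, either this density falls below $\delta$ or a particle arrives.

In the last part, apply the induction hypothesis at level $\nu$ to every subsquare that contains a particle. The expected density of $F_\theta$ there is at most $4(Yk/4)^{-1/10}=o(\delta)$.

Altogether $\mathbb E|F_\theta|/|Q|\le2\delta+o(\delta)\le4\delta$. ∎

## 6 Growth on the sides of an arm

In this section $3\le\alpha\le4$. The small ball removed in the following statement will later contain the tip of the arm.

**Proposition 6.1.** *For each $c_0\in(0,1)$ there is $\varepsilon>0$ such that, for all $\lambda,\delta>0$, the following holds once $q$ is small enough in terms of $c_0,\lambda,\delta,\Lambda$. Let*
$$s\ge q^{-3},\qquad\nu^2\theta^2\ge qs^\alpha,\qquad n=\lceil\log(1/q)\rceil .$$
*Suppose $A(0)\cap B(z,s)$ contains points $y_1,\dots,y_n$ with*
$$|y_i-y_j|\ge c_0s|i-j|/n.\tag{11}$$
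*Then, with probability at least $1-\delta$, for all $z',z''\in B(z,s)$ such that $u_\theta\ge\nu$ on $B(z',c_0s)$,*
$$\mathcal E\Big(\big(B(z,2bs)\setminus B(z'',\varepsilon s)\big)\times(0,\theta]\Big)\ge\lambda q\nu^2 .$$

What matters is that $\lambda$ can be arbitrarily large. We first prove an estimate of this kind assuming a barrier $w$ that grows, on average, at least linearly away from the aggregate. We then construct the barrier. Let $\phi_\ell$ be the uniform probability measure on $[-2\ell,2\ell]^2\cap\mathbb Z^2$.

### 6.1 Summing over jump lengths

**Lemma 6.2.** *Fix $K_0,\lambda,\delta>0$, and let $q$ be small enough. Let $s\ge q^{-3}$ and $\nu^2\theta^2\ge qs^\alpha/4$. Let $w$ be finitely supported, with $0\le w\le K_0$ and $w=0$ on $A(0)$. Suppose $\Delta w=m+F$, where $m$ is a measure on $A(0)$, $|m|\le K_0$ and $\|F\|_2\le K_0/s$. Suppose also that*
$$\langle m,\phi_\ell*w\rangle\ge\frac{\ell}{K_0s}\qquad\text{for all dyadic }\ell\in[qs,\sqrt q\,s].\tag{12}$$
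*Then, with probability at least $1-\delta$, every $v\ge0$ that vanishes on $A(0)$ and satisfies $v\ge w-u_\theta/\nu$ has $\mathcal D(v)\ge\lambda q$.*

*Proof.* Constants may depend on $K_0$. Let $\rho\in[qs,2qs)$ be dyadic, and put $\ell_j=2^j\rho$ for $0\le j\le J$. The parameters below are chosen in the order $c_3,c_4,c_2,K,K_1,j_0,J,q$. Since $\alpha\ge3$,
$$q\nu\theta\ge c\rho^{\alpha/2},\qquad(\ell_j/s)^2\nu^2\theta^2\ell_j^{-\alpha}\ge c2^{-j}.\tag{13}$$
Write $I_\ell=I_\ell(m)$ and $\psi_\ell=\psi_\ell(m)$.

*Step 1: comparison with $I_\ell$.* Consider the inner product
$$(f,f')_\ell=(2\pi)^{-2}\int\overline{\hat f}\,\hat f'\,\frac{1-\hat\phi_\ell}{1-\hat p}.$$
Its multiplier is comparable to $\min(\ell^2,|\xi|^{-2})$. Hence $(m,m)_\ell\approx I_\ell$ by (7), and $(F,F)_\ell\le C(\ell/s)^2$. Since $w$ vanishes on the support of $m$, we have $\langle m,\phi_\ell*w\rangle=(m,m+F)_\ell$. As $\ell_j/s$ is small, (12) gives
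$$I_\ell\approx\langle m,\phi_\ell*w\rangle\ge c\ell/s\qquad(\ell=\ell_0,\dots,\ell_J).\tag{14}$$

*Step 2: large values of $w$.* Put $\kappa_j=K4^jq$ and
$$\Psi_j=\big\langle m,\phi_{\ell_j}*(w1_{\{w>\kappa_j\}})\big\rangle .$$
Suppose that $\Psi_j\ge c_2I_\ell$ for some $\ell=\ell_j$, where $c_2$ is a small constant.

Apply Lemma 2.2(1) in $B(x,3\ell)$, with $\omega=m+|F|$, at each $x$ in the support of $m$. By (6) and Cauchy–Schwarz, $F$ contributes at most $C\ell/s$. So (7) and (14) give
$$\langle m,(\phi_\ell*w^2)^{1/2}\rangle\le CI_\ell .$$
At the same points, Lemma 5.1 and (13) give $\mathbb E\,\phi_\ell*1_{\{u_\theta>\nu\kappa_j/2\}}(x)\le CK^{-1/10}$. By Cauchy–Schwarz, the variable
$$X=\big\langle m,\phi_\ell*(w1_{\{u_\theta>\nu\kappa_j/2\}})\big\rangle$$
has mean at most $CK^{-1/20}I_\ell$. Choose $K$ so that $X\le c_2I_\ell/2$ with probability at least $1-\delta$. On that event,
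$$\frac{c_2I_\ell}4\le\frac{\Psi_j-X}2\le\langle m,\phi_\ell*v\rangle\le C\sum_{\ell\text{-squares }Q}m(Q)\operatorname{av}_{5Q}v\le C\sqrt{I_\ell\,\mathcal D(v)} .$$
The last inequality uses (8) and the vanishing of $v$ on $A(0)$. If also $I_\ell\ge K_1q$, with $K_1$ large, this proves the lemma.

For $j=0$, (14) gives $\Psi_0\ge cI_\rho-K_0Kq$. So for large $K_1$, the inequality $I_\rho\ge K_1q$ by itself implies $\Psi_0\ge c_2I_\rho$. For $j\ge j_0$, with $j_0$ large, $I_{\ell_j}\ge K_1q$ holds automatically by (14). We may therefore assume from now on that
$$I_\rho\le K_1q,\qquad\Psi_j\le c_2I_{\ell_j}\quad(j_0\le j\le J).\tag{15}$$

*Step 3: good scales and squares.* Call $j\ge1$ *regular* if $\psi_{\ell_j}\ge I_{\ell_j}/10$. The ratio $I_{\ell_j}/I_{\ell_{j-1}}$ is always at most $5$, and is at most $10/9$ when $j$ is not regular. By (14) and (15), $I_{\ell_j}/I_\rho\ge c2^j/K_1$. Since $5^{1/4}(10/9)^{3/4}<2$, at least a quarter of the indices $1,\dots,j$ are regular whenever $j_0\le j\le J$, provided $j_0$ is large. Hence
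$$\sum_{\text{regular }j\in[j_0,J]}\frac1j\ge c\log(J/j_0)-1.\tag{16}$$

Fix a regular $j\in[j_0,J]$ and put $\ell=\ell_j$. For an $\ell$-square $Q$, let $B_Q\supset3Q$ be a ball of radius $3\ell$ centred in $Q$. Consider the conditions
$$m(Q)\ge c_3\ell/s,\qquad I_\ell(m1_{B_Q^*})\le m(Q)^2/c_3,\qquad\ell\,\|F1_{B_Q^*}\|_2\le c_3m(Q).\tag{17}$$
Squares that violate one of them contribute at most $Cc_3I_\ell+C\ell^2/(c_3s)^2$ to $\psi_\ell$. For small $c_3$ and $q$, the squares satisfying (17) therefore contribute at least $I_\ell/20$.

Let $Q$ satisfy (17). Since $\ell^{2-\alpha}\le q\ell/s$, (9) gives $\operatorname{av}_{3Q}w\ge c\,m(Q)$. Averaging the bound of Lemma 2.2(1) against $m1_Q/m(Q)$ gives $(\operatorname{av}_{3Q}w^2)^{1/2}\le Cm(Q)$. By the Paley–Zygmund inequality there is $c_4>0$ such that
$$w\ge c_4m(Q)\quad\text{on a proportion at least }c_4\text{ of }3Q.\tag{18}$$

By (18), those of these squares with $c_4m(Q)>\kappa_j$ contribute at most $C\Psi_j\le Cc_2I_\ell$. Discard them. If $c_2$ is small, the remaining family $\mathcal G_j$ satisfies
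$$\sum_{Q\in\mathcal G_j}m(Q)^2\ge c2^jq,\qquad c2^jq\le m(Q)\le C_Jq\quad(Q\in\mathcal G_j).\tag{19}$$
Here and below $C_J$ may depend on all parameters except $q$.

*Step 4: screened squares.* Say that $Q\in\mathcal G_j$ is *screened* at time $t$ if some $\rho$-square $S\subset3Q$ has
$$\operatorname{av}_S(w-u_t/\nu)_+\ge c_4^2m(Q)/8 .$$
A screened square remains screened. Suppose $Q$ is screened at time $\theta$. Apply (8) in $3Q$ to the uniform measure on $S$, for which $I_{\ell_j}\le Cj$, and to $m1_Q/m(Q)$, for which $I_{\ell_j}\le C$. This gives
$$\mathcal D_{3Q}(v)\ge c\,m(Q)^2/j.\tag{20}$$

Let $\mathcal S_Q$ consist of the $\rho$-squares of $3Q$ in which the set in (18) has density at least $c_4/2$. They fill a proportion at least $c_4/2$ of $3Q$. While $Q$ is unscreened,
$$u_t>c_4\nu m(Q)/2\quad\text{on a proportion at least }c_4/4\text{ of each }S\in\mathcal S_Q.\tag{21}$$
Lemma 2.3(2), with the measure $m1_Q/m(Q)$, then shows that particles are born in $B_Q^*$ at rate at least $c\nu\ell_j/s$.

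There are at most $C_J/q$ squares in all the families, and $\nu\theta\ell_j/s\ge cq^{-2}$ by (13). So the following event has probability at least $1-\delta/4$: at time $\theta/3$, every $Q\in\mathcal G_j$, for every $j$, is either screened or has at least $c\nu\theta\ell_j/s$ particles in $B_Q^*$. Call this event $\mathcal A$.

*Step 5: many disjoint screened squares.* During $[\theta/3,2\theta/3]$, call $Q\in\mathcal G_j$ *active* if it had that many particles at time $\theta/3$ and is still unscreened. The birth rate at $x\in3Q$ is then at least $\beta_ju_t(x)$, where
$$\beta_j=c\nu\theta s^{-1}\ell_j^{-1-\alpha}.$$
The $\beta_j$ decrease geometrically, and $x$ lies in at most nine squares $3Q$ at each level. So we can randomly assign each birth to at most one active square, in such a way that $Q\in\mathcal G_j$ is assigned births at $x\in3Q$ at rate $c\beta_ju_t(x)$.

By (21) and (13), an active $Q$ is assigned births in the squares of $\mathcal S_Q$ at total rate at least $c2^{-j}/\theta$. Thin these births to exactly this rate. When $Q$ is inactive, use an auxiliary independent clock of the same rate. The resulting counting processes have constant intensities and no common jumps. They are therefore independent Poisson processes, by Watanabe's characterization [B, Ch. II].

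*Mark* $Q$ if its process jumps. The marks are independent, and have probability $\approx2^{-j}$ at level $j$. Give $Q\in\mathcal G_j$ the weight $m(Q)^2/j$, and let $W$ be the total marked weight. By (16) and (19), for large $J$,
$$\mathbb EW\ge cq\log(J/j_0),\qquad\operatorname{Var}W\le C_Jq^2\,\mathbb EW .$$
For small $q$, therefore, $W\ge\frac12\mathbb EW$ with probability at least $1-\delta/4$.

Discard a marked square $Q\in\mathcal G_j$ if $3Q$ meets $3Q'$ for another marked square $Q'$ of level at least $j$. Given that $Q$ is marked, this has probability at most $C2^{-j}$.

Also discard $Q$ if it is unscreened at time $\theta$. On $\mathcal A$, at time $2\theta/3$ a marked square is either screened or has a particle in some $S\in\mathcal S_Q$. In the second case apply Lemma 5.1 to $S$, at level $c_4\nu m(Q)/2$, over the remaining time. By (13) its parameter is at least $c2^j$. So (21) persists with conditional probability at most $C2^{-j/10}$.

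The expected weight discarded on $\mathcal A$ is thus at most $C2^{-j_0/10}\mathbb EW$. For large $j_0$, it exceeds $\frac14\mathbb EW$ with probability at most $\delta/2$. The remaining squares are screened and have disjoint enlargements $3Q$. By (20), with probability at least $1-\delta$,
$$\mathcal D(v)\ge c\,\mathbb EW\ge cq\log(J/j_0).$$
Choose $J$ so that this exceeds $\lambda q$. ∎

### 6.2 Construction of the barrier

Condition (12) is a weak, local relative of the fact that planar harmonic measure has dimension at most one [Ma, JW]. We prove it directly, by translating random walk paths.

*Proof of Proposition 6.1.* Constants may depend on $c_0$, and after Step 1 also on $\varepsilon$. We take $\varepsilon\le c_0/10$. Replace $z',z''$ by points within distance $\varepsilon s$ of them, from a net in $B(z,s)$ of bounded size. By a union bound it suffices to treat one fixed pair. For $0\le i\le3$ put
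$$\Omega_i=B(z,(b+i\varepsilon)s)\setminus B(z'',(5-i)\varepsilon s).$$
Let $Z_0=B(z',c_0s/4)$, $Z_1=B(z',c_0s/2)$ and $f_i=1_{Z_i}/|Z_0|$. We must show that, with high probability, $u_\theta\ge\nu$ on $Z_1$ implies $\mathcal E(\Omega_3\times(0,\theta])\ge\lambda q\nu^2$.

Let $A=A(\theta/2)$. There is nothing to prove unless $u_A\ge\nu$ on $Z_1$, in which case $A\cap Z_1=\emptyset$. Define
$$h_0=g_{\Omega_0\setminus A}f_0,\qquad h=g_{\Omega_3\setminus A}f_1 .$$
By (6), $h_0\le h\le C$. The maximum principle gives
$$\nu h\le Cu_S\quad\text{whenever }S\cap\Omega_3=A\cap\Omega_3\text{ and }u_S\ge\nu\text{ on }Z_1.\tag{22}$$

*Step 1: the walk from $Z_0$ finds $A$.* Let $\rho\in[qs,2qs)$ be dyadic. Apply Lemma 5.1 at level $\sqrt q\,\nu$ to the $\rho$-square containing each $y_i$. The parameter is at least $cq^{-1/2}$. So, except with probability $Cnq^{1/20}$, we have $u_A\le\sqrt q\,\nu$ on half of each of these squares.

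Let $m_*$ be the average of the uniform measures on these halves, and let $g=g_{B(z,bs)}$. By (6) and (11),
$$gm_*\le\frac Cn\log\frac1q+\frac Cn\sum_{i\le n}\log\frac{Cn}i\le C .$$

Start a walk with law $f_0$, and stop it on leaving $\Omega_0\setminus A$. Let $m_0$ and $m'$ be the restrictions of its final law to $A\cap\Omega_0$ and to $B(z'',5\varepsilon s)$. Then
$$gf_0=h_0+g(m_0+m').$$
Evaluating at $z''$ and using (6) gives $|m'|\le C/\log(1/\varepsilon)$ for small $\varepsilon$. Integrating against $m_*$, and using (22) with $S=A$, gives
$$1\le C\sqrt q+C|m_0|+C|m'| .$$
Fix $\varepsilon$ small. Then $|m_0|\ge c$ for small $q$.

*Step 2: a macroscopic translation.* We have $\Delta h_0\ge m_0$ off $Z_0$. Some square $Q$ of side $\lfloor\varepsilon s/10\rfloor$ has $m_0(Q)\ge c$. As $Q$ meets $A$, the support of $\chi_Q$ avoids $Z_0$. So (9) gives $\operatorname{av}_{3Q}h_0\ge c$. Averaging over translations, we find $x_*$ with $|x_*|\le\varepsilon s/2$ and
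$$\sum_xm_0(x)h_0(x+x_*)\ge c.\tag{23}$$

Give a finite path $(\pi_0,\dots,\pi_k)$ in $\Omega_0$ the weight $f_0(\pi_0)f_0(\pi_k)\prod_ip(\pi_{i+1}-\pi_i)$. Let $\Phi$ be the total weight of the paths that avoid $A$ and meet $A+x_*$. Put
$$v_0=h_0-g_{\Omega_0\setminus(A\cup(A+x_*))}f_0 .$$
Then $\Phi=\langle f_0,v_0\rangle=\mathcal D(v_0)$.

Let $\tilde m$ be $m_0$ translated by $x_*$. Since $v_0=h_0$ on $A+x_*$, (23) says that $\langle\tilde m,v_0\rangle\ge c$. For the Green function $g'$ of $B(z,2bs)$ we have $g'm_0\le g'f_0\le C$. So (6) gives $\langle\tilde m,g\tilde m\rangle\le C$. By Cauchy–Schwarz, $\langle\tilde m,v_0\rangle^2\le\langle\tilde m,g\tilde m\rangle\,\mathcal D(v_0)$. Hence $\Phi\ge c$.

*Step 3: small translations.* Let $\ell\in[qs,\sqrt q\,s]$ be dyadic, and let $k=\lceil s/\ell\rceil$. Put $x_0=0$ and $x_k=x_*$. For $0<i<k$, choose $x_i$ independently and uniformly in $B(ix_*/k,\ell/2)$. Then $|x_i|\le\varepsilon s$, and the law of each increment $e_i=x_{i+1}-x_i$ is at most $C\phi_\ell$.

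Every path counted by $\Phi$ avoids $A+x_i$ and meets $A+x_{i+1}$, for some $i$. Cut it at its first visit to $A+x_{i+1}$, say at $x+x_{i+1}$, where $x\in A\cap\Omega_1$.

Translate the first piece by $-x_{i+1}$. It becomes a path in $\Omega_1$ from $Z_1$ that first meets $A$ at $x$. Such pieces have total weight at most $p*h(x)=\Delta h(x)$.

Translate the second piece by $-x_i$. It becomes a path in $\Omega_1\setminus A$ from $x+e_i$ to $Z_1$. Such pieces have total weight at most $h(x+e_i)$.

Summing over $i$ and $x$ and taking expectations, we obtain
$$c\le\Phi\le\frac{Cs}\ell\sum_{x\in A\cap\Omega_1}\Delta h(x)\,(\phi_\ell*h)(x).\tag{24}$$

*Step 4: conclusion.* Let $\chi$ be a smooth cutoff that equals one on $\Omega_2$ and is supported in $\Omega_3$. Put $w=c\chi h$ and $m=c\chi1_A\Delta h$, where $c$ is the reciprocal of the constant in (22). Then $\Delta w=m+F$, where
$$F(x)/c=-\chi(x)f_1(x)+h(x)\Delta\chi(x)+\sum_yp(x-y)(\chi(y)-\chi(x))(h(y)-h(x)).$$
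Each term has $\ell^2$ norm at most $C/s$. For the last, use Cauchy–Schwarz and $\mathcal D(h)=\langle f_1,h\rangle\le C$. Also $|m|\le C$, and (24) gives (12).

Apply Lemma 6.2 to the process restarted at time $\theta/2$. Let $S=A\cup(A(\theta)\setminus\Omega_3)$. If $u_\theta\ge\nu$ on $Z_1$, then $u_S\ge\nu w$ by (22). So $v=(u_S-u_\theta)/\nu$ is admissible in Lemma 6.2. When the conclusion of that lemma holds, Lemma 2.1 gives
$$\mathcal E(\Omega_3\times(\theta/2,\theta])\ge\nu^2\mathcal D(v)\ge\lambda q\nu^2.\qquad∎$$

## 7 Walks with finite third moment

We now prove Proposition 4.1 for $\alpha\ge3$, including the boundary case $\alpha=3$. We will fix constants $\delta$ and $\lambda$, and then take $q$ small. Let $L$ be the largest dyadic number with $q\log L\le c_\#$, and put
$$\varepsilon_0=\frac{\log2}{\log L}.$$
All these choices depend only on $\Lambda$. Assume $3\le\alpha\le3+\varepsilon_0$ and $\mathsf H(r)$. We prove $\mathsf H(Lr)$, in the notation and time units of §4.3.

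Suppose that the advance occurs and that the particles $y_1,\dots,y_N$ of Lemma 4.3 exist. Each accounts for energy at least $cE/L$. Since they are leading,
$$|y_i-y_j|\ge|T_i-T_j|\ge c_1r|i-j|.\tag{25}$$
Let $\Sigma$ be the set of space-time points $(y_i,T_i)$. We find side growth at many different distances from $\Sigma$, and add up its energy.

**Blocks.** Let $n\in[L^{1/4},L^{1/2}]$ be dyadic. Divide the sequence into blocks of $4n$ consecutive particles. At least $cL/n$ of the blocks have both path length and time span at most $Cnr$. Keep only these.

Put $s=Knr$, with $K$ a large dyadic constant, and $c_0=c_1/(2bK)$. For each block choose $z\in(s/4)\mathbb Z^2\cap B(0,5R)$ such that $B(z,s)$ contains all the balls $B(y_i,2Mr)$ of the block. Let $\varepsilon=\varepsilon(c_0)$ be given by Proposition 6.1. Number the particles of a block from $1$ to $4n$.

**A lower bound on $u$.** The last $n$ particles of the block are at distance at least $c_1nr=2bc_0s$ from the aggregate at time $T_{2n}$. Their intervals $J_i$ come after that time. Their balls $B(y_i,2Mr)$ are covered by a bounded number of balls of radius $c_0s$ centred among them. One of these, say $B(z',c_0s)$, therefore receives energy at least $cnE/L$ after $T_{2n}$. By Lemma 2.3(1),
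$$u\ge\nu\ \text{ on }B(z',c_0s)\text{ up to time }T_{2n},\qquad\text{where }\nu^2=cnE/L.\tag{26}$$

**Removing the tip.** Divide time into intervals of length $\eta s$, where $\eta\le\varepsilon/2$ is a small constant. The interval $[T_n,T_{2n}]$ contains at least $c/\eta$ disjoint triples of consecutive intervals. The block has path length at most $s$. So in one of these triples, the $y_i$ born there form a set of diameter at most $C\eta s\le\varepsilon s/2$.

Let $z''$ be one of those $y_i$, or $z$ if there are none. Let $(T,T+\eta s]$ be the middle interval of the triple. The *cell* of the block is
$$\big(B(z,2bs)\setminus B(z'',\varepsilon s)\big)\times(T,T+\eta s].$$
Every point of the cell is at space-time distance between $\eta s$ and $Cs$ from $\Sigma$. Cells with the same $n$ have disjoint time intervals. Hence the cells, over all $n$, have bounded overlap. They all lie in $\Omega$ and before time $\tau$, so
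$$\sum_{\text{cells}}\mathcal E(\text{cell})\le CE.\tag{27}$$

**The energy of a cell.** In the original time units a cell lasts for $\theta'=\eta s\theta/R$, and
$$\nu^2\theta'^2\ge cqs^3R^{\alpha-3}\ge q's^\alpha,\qquad q'=cq .$$
For small $q$ we have $s\ge L^{1/4}\ge q'^{-3}$. By (25), equally spaced indices among the first $n$ particles give $\lceil\log(1/q')\rceil$ points satisfying (11). The hypotheses of Proposition 6.1 thus hold at time $T$, with $q'$ and $\theta'$.

The cells were selected using the future, so we cannot apply that proposition to them directly. Instead we apply it to a larger family that depends only on the past. For each $n$, call a pair $(z,T)$, with $z\in(s/4)\mathbb Z^2\cap B(0,5R)$ and $T\in\eta s\mathbb N$, a *candidate* if

- $\mathcal E(\Omega\times(0,T])\le E$;
- $\mathcal E(B(z,s)\times(T-s,T])\ge cnE/L$;
- at time $T$ the aggregate has $\lceil\log(1/q')\rceil$ points in $B(z,s)$ satisfying (11).

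Whether $(z,T)$ is a candidate is decided by time $T$. Every block gives a candidate, its first $n$ particles supplying the second condition. Distinct blocks with the same $n$ give distinct candidates. The first two conditions ensure that there are always at most $CL/n$ candidates.

Say that a candidate *fails* if the conclusion of Proposition 6.1, with parameters $q',\nu,\theta'$, fails for the process restarted at $T$. Let $F_n$ be the number of failures. By the Markov property,
$$\mathbb E\sum_nnF_n\le C\delta L\log L .$$
On the other hand, the sum of $n$ over all blocks, of all sizes, is at least $cL\log L$. Fix $\delta$ so small that $\sum_nnF_n$ is less than half of this, except with probability $\delta_0/2$.

By (26), the cell of a block whose candidate does not fail has energy at least $\lambda q'\nu^2\ge c\lambda qnE/L$. Outside the exceptional event, (27) therefore gives
$$CE\ge c\lambda qE\log L\ge c\lambda c_\#E/2 .$$
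The constants here do not depend on $\lambda$ or $q$. Fix $\lambda$ so large that this inequality is false. Then take $q$ small enough for Proposition 6.1, Lemma 4.3 and $\mathsf H(1)$.

The advance can thus occur only on the exceptional event of Lemma 4.3 or on the one just defined. Their total probability is at most $\delta_0$. So $\mathsf H(r)$ implies $\mathsf H(Lr)$. This proves Proposition 4.1, and with it Theorem 1. ∎
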